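\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathsf V}
\newcommand{\T}{\mathsf T}
\newcommand{\K}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\bA}{\mathbb A}
\newcommand{\BI}{\mathrm{BI}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Alg}{\mathfrak{Alg}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
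\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\title{The instanton TQFT extends to circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend instanton Floer theory over $\C$ to a topological quantum field theory in dimensions $1$, $2$, $3$ and $4$. The result is a symmetric monoidal functor of $(\infty,3)$-categories whose restriction to closed $3$-manifolds is the $\infty$-categorical instanton TQFT. Every closed surface is assigned the derived category of a dg algebra with finite-dimensional homology. The circle is assigned the modules over a monoidal dg category, namely the category of the surface of genus two. This gives bordered and cornered pairing theorems for instanton homology.

We also show that the theory has no extension to points with values in the Morita category of $E_3$-algebras, although it does extend after an enlargement of the target.
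\end{abstract}
\maketitle

\section{Introduction}

A topological quantum field theory (TQFT) computes the invariant of a manifold by cutting it along hypersurfaces. An \emph{extended} TQFT allows the hypersurfaces to be cut again \cite{Lurie}. In dimension four it should assign chain complexes to $3$-manifolds, categories to surfaces and $2$-categories to circles.

For Donaldson--Floer theory, such a structure has been sought since the 1990s. Fukaya \cite{Fukaya} proposed to assign to a surface the Fukaya category of its moduli space of flat connections, and Wehrheim--Woodward \cite{WW} built a symplectic theory of this kind for connected surfaces. In Heegaard Floer theory, gluing along surfaces is bordered Floer homology \cite{LOT}, and gluing along intervals in a surface is the subject of cornered Floer homology \cite{DM,DLM,MR}. To our knowledge, no gauge-theoretic Floer theory has been extended to circles.

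Ye \cite{Ye} lifted instanton homology to a symmetric monoidal functor $CI$ of $\infty$-categories. Two further steps are proposed in \cite[\S2.3]{Ye}. The first is an extension to surfaces with values in the Morita category of algebras, following ideas of Baldwin--Bloom and Culler. The second, more speculative, is an extension to points with values in Haugseng's Morita category of $E_3$-algebras. Over $\C$, we carry out the first step, continue to circles, and prove that the second step is impossible.

As in \cite{Ye}, all manifolds carry an $SO(3)$-bundle and an almost complex structure on the tangent bundle stabilized to rank four. A surface or $3$-manifold is \emph{admissible} if each component contains a closed oriented surface on which $w_2$ is nonzero. In \S\ref{sec:bord} we define symmetric monoidal $(\infty,n)$-categories $\BI_n$, for $1\le n\le4$, whose objects are closed $(4-n)$-manifolds. Each is the endomorphism category of $\varnothing$ in the next. The category $\BI_1$ consists of admissible closed $3$-manifolds and cobordisms with positive boundaries. There is no restriction on manifolds of dimension at most two.

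Let $\V=\T_1$ be the $\infty$-derived category of $2$-periodic complexes over $\C$. Let $\T_2$ be the $2$-category of presentable $\V$-linear categories, and let $\T_3$ and $\T_4$ be its higher analogues (\S\ref{sec:prelim}).

\begin{theorem}[Theorems \ref{thm:surfaces} and \ref{thm:circles}, Corollary \ref{cor:algebra}]\label{thm:main}
There is a symmetric monoidal functor of $(\infty,3)$-categories
\[
CI_3:\BI_3\longrightarrow\T_3
\]
with the following properties.
\begin{enumerate}
\item Its restriction to $\BI_1$ is the instanton functor $CI$ over $\C$, normalized as in Proposition \ref{prop:CI}.
\item Its restriction $CI_2:\BI_2\to\T_2$ sends every closed surface $\Sigma$ to the derived category of a dg algebra $A_\Sigma$ with finite-dimensional homology. If $\Sigma$ is admissible, then $A_\Sigma$ is homologically smooth.
\item Let $F$ be a once-punctured torus and $DF$ its double. Then $\cA=CI_2(DF)$ is a monoidal dg category, and $CI_3(S^1)$ is the $2$-category of $\cA$-modules.
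\end{enumerate}
\end{theorem}

Functoriality contains the pairing theorems. If a closed $3$-manifold is cut along $\Sigma$ into an admissible piece $N_1$ and a piece $N_2$ without closed components, then
\[
CI(N_2\cup_\Sigma N_1)\simeq CI_2(N_2)\otimes_{A_\Sigma}CI_2(N_1).
\]
If a closed surface is cut along a circle into $F_1$ and $F_2$, then
\[
CI_2(F_2\cup F_1)\simeq CI_2(F_2\cup F)\otimes_{\cA}CI_2(F\cup F_1).
\]
A $3$-manifold with corners gives an $\cA$-linear functor, and $4$-dimensional cobordisms give natural transformations. All these gluings are coherently compatible.

Our second result concerns points. Its first part is a formal consequence of Theorem \ref{thm:main}. It is analogous to the situation for Reshetikhin--Turaev theories, which become fully local after an enlargement of the target \cite{FST}.

\begin{theorem}[Corollary \ref{cor:point} and Theorem \ref{thm:nogo}]\label{thm:points}\leavevmode
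\begin{enumerate}
\item The functor $CI_3$ extends to a symmetric monoidal functor from $\BI_4$ to an $(\infty,4)$-category that contains $\T_4$ as a full subcategory.
\item No symmetric monoidal functor from $\BI_4$ to the Morita category $\Alg_3(\V)$ of $E_3$-algebras induces instanton homology on $\BI_1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Complex coefficients are used for the eigenspace decompositions and in Lemma \ref{lem:picard}. We do not obtain Theorem \ref{thm:main} over $\Z$, and we do not decide whether the theory extends to points in $\T_4$ itself.
\end{remark}

We now explain the main steps. The natural first guess for the category of a surface $X$ is the category $\cC(X)$ generated by the $3$-manifolds that bound $X$, with Floer complexes as morphisms. This is the proposal of \cite[\S2.3]{Ye}, a categorified form of the universal construction of \cite{BHMV}. It is not monoidal. A connected admissible surface $S$ bounds nothing, so $\cC(S)=0$, whereas $\cC(S\sqcup S^\vee)$ contains the cylinder, whose endomorphism algebra is $I(S^1\times S)$.

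To repair this, we split $S$ according to the eigenvalues of the $\mu$-operators. The summands with top eigenvalue are invertible, which is a categorical form of the excision theorem of Kronheimer--Mrowka \cite{KM10}. The other summands are built from surfaces of smaller genus. This uses a positive relation among Dehn twists, as in the generation arguments of Seidel \cite[\S5]{Seidel} and Smith \cite{Smith}. We then trivialize the invertible summands coherently. The obstruction vanishes because the Picard spectrum of superalgebras is a truncated Brown--Comenetz dual of the sphere. After this step, the K\"unneth formula holds for all surfaces.

For circles, the key statement is that the category of the torus is generated by $3$-manifolds in which a given slope bounds a punctured torus. It implies that the annulus is built from two disjoint punctured tori, by a derived version of condensation \cite{GJF}.

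Finally, in a theory defined by an $E_3$-algebra, a Dehn twist acts by an algebra automorphism. This would bound the growth of Floer homology under iterated twisting.

The categorical tools are collected in \S\ref{sec:prelim}, and the cobordism categories and gauge-theoretic inputs in \S\ref{sec:bord}. We study $\cC(X)$ in \S\ref{sec:bounding}. Surfaces, circles and points are treated in \S\ref{sec:surfaces}, \S\ref{sec:circles} and \S\ref{sec:points}.

\section{Preliminaries on higher categories}\label{sec:prelim}

In this section, we prove four general lemmas. All categories are $\infty$-categories, and $\Omega$ denotes the endomorphisms of the monoidal unit. A morphism $f$ is \emph{adjointable} if it has a right adjoint, which we write as $f^r$.

\subsection{Presentable targets}
Fix an inaccessible cardinal $\kappa$. Let $\Pr$ be the category of $\kappa$-compactly generated categories and functors preserving colimits and $\kappa$-compact objects. It is a commutative algebra in itself. Put
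\[
\T_1=\V,\qquad \T_{n+1}=\Mod_{\T_n}(\Pr).
\]
Then $\T_n$ is a symmetric monoidal $(\infty,n)$-category, and $\Omega\T_{n+1}$ consists of the $\kappa$-compact objects of $\T_n$. This is the $\V$-linear form of Stefanich's construction \cite{Stefanich}. The objects we use are built from $\kappa$-small data, so we simply write $\Omega\T_{n+1}=\T_n$.

Let $\cW$ be a commutative algebra in $\Pr$. A set of objects \emph{generates} a $\cW$-module if it does so under colimits and tensors. An object $a$ is \emph{atomic} if $\Hom(a,-)$ preserves colimits and tensors. For $\cW=\V$ this means compact, and the image of a functor generates if and only if its right adjoint is conservative.

We use the following facts about enriched presheaves \cite{Hinich,RZ}. The presheaf category $\cP(\cB)$ is the free cocompletion of a $\cW$-enriched category $\cB$, and $\cP$ is symmetric monoidal. Representable presheaves are atomic. Conversely, a module generated by a set of atomic objects is the presheaf category on those objects.

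\begin{definition}
An \emph{enlargement} of $\T_n$ is a fully faithful morphism $u:\T_n\to\K$ of commutative algebras in $\Pr$ whose right adjoint $\Gamma=\Hom(\one,-)$ preserves colimits and is $\T_n$-linear.
\end{definition}

\begin{lemma}\label{lem:base}
Let $\cB$ be a small symmetric monoidal $(\infty,n)$-category, $n\ge2$, and let $Z:\Omega\cB\to\T_{n-1}$ be a symmetric monoidal functor. There are an enlargement $\K$ of $\T_n$ and a symmetric monoidal functor $y:\cB\to\K$ with $\Omega y=Z$, such that each $\Gamma(yX)$ is generated by the morphisms $\one\to X$ of $\cB$.
\end{lemma}
\begin{proof}
Let $\cW$ be the category of $(\infty,n-1)$-categories. The unit of $\cP(\cB)$ is atomic, with endomorphisms $\Omega\cB$. Hence the symmetric monoidal functor $\Mod_{\Omega\cB}(\cW)\to\cP(\cB)$ is fully faithful, and its right adjoint, evaluation at $\one$, is linear and preserves colimits. The functor $Z$ extends to $\cP(\Omega\cB)\to\T_{n-1}$. It therefore gives a colimit-preserving symmetric monoidal functor
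\[
\Mod_{\Omega\cB}(\cW)\longrightarrow\T_n,\qquad M\longmapsto\cP(M)\otimes_{\cP(\Omega\cB)}\T_{n-1}.
\]
Let $\K$ be the base change of $\cP(\cB)$ along it, and let $y$ be induced by the Yoneda embedding. Base change preserves linear adjunctions and the invertibility of their units. Thus $\K$ is an enlargement, and $\Gamma(yX)$ is the image of $\Hom_\cB(\one,X)$ under the displayed functor.
\end{proof}

We omit $y$ from the notation. The functor $\Gamma$ is lax symmetric monoidal, with structure maps
\[
m:\Gamma X\otimes\Gamma X'\longrightarrow\Gamma(X\otimes X').
\]
An object in the essential image of $m$ is called \emph{split}. If $X$ is in the image of $u$, then $m$ is an equivalence by linearity.

\begin{lemma}\label{lem:kunneth}
Let $\K$ be an enlargement of $\T_n$.
\begin{enumerate}
\item An adjointable morphism $a:\one\to X$ is atomic in $\Gamma X$, and $\Hom(a,b)=a^rb$.
\item If $\Gamma X$ and $\Gamma X'$ are generated by adjointable morphisms, then $m$ is fully faithful. Hence split objects are closed under colimits, tensors and retracts.
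\item If $X$ is dualizable and $\coev_X$ is split, then $X$ is in the image of $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply $\Gamma$ to the adjunction. For (2), the source of $m$ is generated by the atomic objects $a\otimes a'$. Their images are atomic, and on both sides $\Hom(a\otimes a',b\otimes b')=a^rb\otimes a'^{\,r}b'$. Full faithfulness follows by extending under colimits and tensors, first in the second variable and then in the first.

For (3), linearity gives $\Hom(X,u\Gamma X)=\Gamma X\otimes\Gamma X^\vee$, and composition with the counit $u\Gamma X\to X$ is $m$. So $\id_X$ lifts, and $X$ is a retract of $u\Gamma X$.
\end{proof}

\begin{lemma}\label{lem:condense}
Let $s:G\to C$ be an adjointable morphism in a $\T_2$-module. If the image of $s\circ-:\Hom(C,G)\to\Hom(C,C)$ generates, then $C$ lies in the submodule generated by $G$.
\end{lemma}
\begin{proof}
Let $\pi:C'\to C$ be the coreflection of $C$ into that submodule. It induces an equivalence on $\Hom(G,-)$. So $s$, as a right module over the monad $t=s^rs$, lifts to $\tilde s:G\to C'$. Form the bar construction $\sigma=\tilde s\otimes_ts^r\in\Hom(C,C')$. The canonical map $\pi\sigma=s\otimes_ts^r\to\id_C$ becomes the equivalence $t\otimes_ts^r\to s^r$ after composition with $s^r$. Since $s^r\circ-$ is conservative, $\pi\sigma\simeq\id_C$. Thus $C$ is a retract of $C'$.
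\end{proof}

\subsection{Trivializing invertible objects}
Let $\Cl\in\T_2$ be the category of modules over the Clifford algebra $\Cl_1$ on one odd generator. It is invertible of order two.

\begin{lemma}\label{lem:picard}
Let $\K$ be an enlargement of $\T_2$, and let $G$ be a small group of equivalence classes of invertible objects, containing $\Cl$. Suppose that for each $L\in G$ the category $\Gamma L$ is generated by adjointable morphisms whose endomorphism algebras have finite-dimensional homology. Then there is a commutative algebra
\[
\bA=\bigoplus_{p\in G/\Cl}L_p,\qquad L_p\in G,
\]
such that $\Mod_\bA(\K)$ is an enlargement of $\T_2$ in which every $L\in G$ becomes $\one$ or $\Cl$.
\end{lemma}
\begin{proof}
We first show that $\Gamma L\ne0$ implies $L\in\{\one,\Cl\}$. Take a nonzero generator $a:\one\to L$. The counit $aa^r\to\id_L$ is a nonzero map to the unit of $\End(L)\simeq\V$, so it has a section. The section makes $D=H_*(a^ra)$ a separable superalgebra, hence a semisimple one. After passing to a summand of $a$, we may assume $D=\C$ or $D=\Cl_1$.

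If $D=\C$, the unit is invertible. Then $aa^ra\simeq a$, so $aa^r\in\V$ is one-dimensional and the counit is invertible too. Hence $L\simeq\one$. If $D=\Cl_1$, tensor $a$ with the free module in $\Cl$. Since $\Cl_1\otimes\Cl_1=\End(\C^{1|1})$, a summand has endomorphism algebra $\C$, and the first case gives $L\otimes\Cl\simeq\one$.

Let $P_0\subset P$ be the parts of the Picard spectrum of $\K$ on the components $\{\one,\Cl\}\subset G$, and put $\Pi=G/\Cl$. There is a cofiber sequence $P_0\to P\to H\Pi$. We claim that $[H\Pi,\Sigma P_0]=0$.

The groups $\pi_0,\pi_1,\pi_2$ of $P_0$ are $\Z/2,\Z/2,\C^\times$, and its higher homotopy groups are $\C$-vector spaces. Since $H\Pi$ is rationally concentrated in degree zero, $[H\Pi,\Sigma\tau_{\ge3}P_0]=0$. The truncation $\tau_{\le2}P_0$ is the Picard spectrum of complex superalgebras, which is the connective cover of $\Sigma^2I_{\C^\times}$ \cite{Freed}. Indeed, the Hopf map takes $\Cl$ to the odd line and the odd line to $-1$. As $H\Pi$ is connective, $[H\Pi,\Sigma\tau_{\le2}P_0]$ injects into
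\[
[H\Pi,\Sigma^3I_{\C^\times}]=\Hom(\pi_3H\Pi,\C^\times)=0.
\]
This proves the claim.

Choose a section $H\Pi\to P$. It is a symmetric monoidal functor $p\mapsto L_p$ from $\Pi$ to $\K$, so its colimit $\bA$ is a commutative algebra with $\bA\otimes L_p\simeq\bA$. The first part of the proof gives $\Gamma L_p=0$ for $p\neq0$. Hence $\Gamma\bA=\V$, and $\Mod_\bA(\K)$ is an enlargement.
\end{proof}

\section{Extended cobordism categories for instantons}\label{sec:bord}

In this section, we define the source categories and state the results from gauge theory that we use.

\subsection{Basic setup}
Let $\theta:BGL(2,\C)\times BSO(3)\to BO(4)$ be the tangential structure of \cite[\S5.1]{Ye}. Let $\mathrm{Bord}_4^\theta$ be the fully extended cobordism category \cite{Lurie,CS}. All its objects have duals, and its morphisms of dimension at most three have adjoints.

\begin{definition}
A $3$-dimensional cobordism, possibly with corners, is \emph{allowed} if each component meets the source or is admissible. A $4$-dimensional cobordism between allowed cobordisms is \emph{allowed} if each component meets the target. These conditions hold for identities and are preserved by disjoint union and by all compositions. They therefore define a symmetric monoidal sub-$4$-fold Segal space, whose completion is $\BI_4$. Put $\BI_{n-1}=\Omega\BI_n$.
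\end{definition}

The unit and counit of an adjunction between a cobordism $Q$ and its reverse are both $Q\times I$. Checking which of them are allowed gives the following.

\begin{itemize}
\item[(B1)] An allowed $3$-dimensional cobordism all of whose components meet the target is adjointable.
\item[(B2)] A surface $F:\varnothing\to X$ without closed components has a left adjoint $F^l$ in $\BI_3$. The unit $\id_X\to FF^l$ is adjointable by (B1).
\item[(B3)] Closed $1$-manifolds are dualizable in $\BI_3$. Admissible closed surfaces are dualizable in $\BI_2$.
\end{itemize}

The almost complex structures $J$ are sections of a bundle with fiber $S^2$. On a closed connected surface they are classified by a \emph{degree} in $\Z$. A structure on the boundary of a connected $3$-manifold extends if and only if its total degree is zero. A structure always extends over a $2$-handle.

\subsection{Gauge theory}
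We use determinant-$1$ gauge transformations throughout. The subgroups of $H^1(-;\Z/2)$ used in \cite{Ye} can be removed over $\C$, as follows. For $W:Y_-\to Y_+$, put $n(W)=b_0(Y_+)-b_0(W)$.

\begin{proposition}\label{prop:CI}
There is a symmetric monoidal functor $CI:\BI_1\to\V$ that sends $Y$ to its instanton complex, and a family of cobordisms $W$ to $2^{n(W)}$ times the usual count.
\end{proposition}
\begin{proof}
We follow \cite[Theorem 6.4]{Ye}, for positive boundaries, with the subgroups omitted. The functor is produced there from the family counts by \cite[Propositions 5.10 and 5.12]{Ye}. The subgroups serve only to identify the count on a broken face with a composite. Without them, a solution on $W=W_1\cup_YW_0$ broken along $Y$ can be glued in one way for each element of the cokernel of
\[
H^0(W_0;\Z/2)\oplus H^0(W_1;\Z/2)\longrightarrow H^0(Y;\Z/2).
\]
This group has order $2^{n(W_0)+n(W_1)-n(W)}$. The gluings are permuted by the Poincar\'e duals of the components of $Y$, which preserve the orientations defined by $J$ \cite[\S5.1]{KM11}. So the rescaled counts satisfy the composition formula. The other hypotheses are unaffected, because $n$ is additive under disjoint union, constant in families and zero on cylinders.
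\end{proof}

We write $I$ for the homology of $CI$, and use the following results.

\smallskip
(G1) \emph{Cobordism maps} \cite[\S5]{KM11}, \cite[\S6.1]{Ye}. The map $I(W)$ is defined, and satisfies the composition law, whenever no closed components occur. The cylinder $Y\sqcup-Y\to\varnothing$ induces a perfect pairing. A change of $J$ changes only parities and signs.

\smallskip
(G2) \emph{Eigenvalues} \cite{Munoz}, \cite[\S7]{KM10}. Let $S$ be a connected admissible surface of genus $g\ge1$, and give $S^1\times S$ the pulled-back bundle. The ring $I(S^1\times S)$ is generated from its unit by the $\mu$-operators of classes in $H_*(S)$. The joint spectrum of $(\mu(S),\mu(\pt))$ is
\[
\sigma_g=\{(2j\,i^k,\ 2(-1)^k)\mid 0\le j\le g-1,\ k\in\Z/4\}.
\]
We call $\lambda\in\sigma_g$ \emph{top} if $j=g-1$, so the other elements form $\sigma_{g-1}$. Each generalized eigenspace $I(S^1\times S)_\lambda$ is a local ring, and it is $\C$ when $\lambda$ is top. If $S\subset Y$, the ring acts on $I(Y)$ through the corresponding $\mu$-operators. Its idempotent $e_\lambda$ therefore acts as the projection to the generalized eigenspace.

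Mu\~noz treats the quotient by an involution of degree four. The full ring is the product of his ring and a copy with the disjoint, rotated spectrum; see the remark after \cite[Proposition 7.1]{KM10}.

\smallskip
(G3) \emph{Exact triangles} \cite{Scaduto}, \cite[Theorem 7.16]{Ye}. A \emph{triad} is a sequence of $2$-handle cobordisms $Y^j\to Y^{j+1}$, $j\in\Z$, each attached along a $(-1)$-framed meridian of the previous attaching circle, with $w_2$ nonzero on the resulting $(-1)$-spheres. The manifolds and bundles are $3$-periodic, and the reverse of a triad is a triad. If the complement of the attaching circle is admissible, the groups $I(Y^j)$ form a long exact sequence.

Suppose a further $2$-handle $Y^j\to\hat Y^j$ is attached along a disjoint circle, and the complement of both circles is admissible. Then the mapping cones of $CI(Y^j)\to CI(\hat Y^j)$ also form a long exact sequence in homology. Its maps are induced by the squares in $\BI_1$ that interchange the two handles. This is the case $n=2$ of Ye's theorem. The particular choice of $J$ made there affects only parities and signs.

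\begin{lemma}\label{lem:torus}
Let $Y$ be a connected admissible closed $3$-manifold, and let $T\subset Y$ be a torus or a sphere on which $w_2$ vanishes. Then $\mu(T)$ is nilpotent on $I(Y)$.
\end{lemma}
\begin{proof}
A sphere is homologous to a torus, so assume $T$ is a torus. Place $T$ and a connected admissible surface $R$ at different levels of $Y\times I$, and join them by an arc. A neighborhood $W$ of the union has boundary $Y'=T^3\#(S^1\times R)$, with trivial bundle on $T^3$. The operator $\mu(T)^k$ on $I(Y)$ is obtained by inserting $\mu(T)^kI(W)\in I(Y')$ into the complement of $W$. The joint spectrum of $\mu(H_2(T^3))$ on $I(Y')$ is a finite $SL(3,\Z)$-invariant subset of $H^2(T^3;\C)$. It is therefore contained in $\{0\}$.
\end{proof}

\section{Categories of bounding manifolds}\label{sec:bounding}

In this section, we decompose an admissible surface into invertible pieces and pieces of smaller genus.

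Apply Lemma \ref{lem:base} to $\BI_2$ and $CI$, and let $\K$ be the resulting enlargement of $\T_2$. Put $\cC(X)=\Gamma X$ for a closed surface $X$. Closed components of a $3$-manifold act by tensoring with a complex. Hence, by (B1) and Lemma \ref{lem:kunneth}, $\cC(X)$ is compactly generated by the admissible $3$-manifolds $N$ with boundary $X$ and no closed components, and
\[
\Hom(N,N')=CI(-N\cup_XN').
\]
Composition is induced by the usual cobordism, which contains a copy of $N'\times I$. If $R$ is admissible, then $\Hom_\K(R,X)=\cC(R^\vee\sqcup X)$, and we pass freely between these two descriptions.

\begin{lemma}\label{lem:basic}
Let $N,N'$ be generators of $\cC(X)$.
\begin{enumerate}
\item If they have the same underlying manifold and bundle relative to $X$, then they are equivalent up to shift.
\item For every nonzero $x\in H_*\Hom(N,N')$ there is $x'\in H_*\Hom(N',N)$ with $x'x\ne0$.
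\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use (G1) to identify $H_*\Hom(N,N')$ and $H_*\Hom(N',N)$ with $H_*\End(N)$ up to shift. The classes corresponding to $\id_N$ compose to $\pm\id$ in both orders. For (2), cap the composition cobordism with $N\times I$. The result is the cylinder on $-N\cup_XN'$, which induces a perfect pairing.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $f^j:N^j\to N^{j+1}$ be a triad of generators of $\cC(X)$, for which the complement of the attaching circle is admissible. Then the cone $C$ of $f^0$ lies in the thick subcategory generated by $N^2$.
\end{lemma}
\begin{proof}
The complex $\Hom(C,N^j)$ is the fiber of the map $CI(-N^1\cup N^j)\to CI(-N^0\cup N^j)$ given by the reversed handle of $f^0$. So (G3) says that
\[
H_*\Hom(C,N^{-1})\to H_*\Hom(C,N^0)\to H_*\Hom(C,N^1)
\]
is exact. Therefore the canonical map $C[-1]\to N^0$ factors through $N^{-1}$. Applying (G3) to the reversed triad shows that
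\[
H_*\Hom(N^2,C)\to H_*\Hom(N^1,C)\to H_*\Hom(N^0,C)
\]
is exact. Therefore $N^1\to C$ factors through $N^2$. By Lemma \ref{lem:basic}(1), $N^{-1}$ is a shift of $N^2$. In the Verdier quotient by $N^2$, both maps adjacent to $C$ in its defining triangle vanish, so $C$ vanishes there.
\end{proof}

Let $S$ be a connected admissible surface of genus $g$, and write $\Delta=\id_S$ for its cylinder. Then $H_*\End(\Delta)=I(S^1\times S)$. If $g=0$, there are no flat connections, so $S=0$ in $\K$. For $g\ge1$, the idempotents $e_\lambda$ split every category $\Hom_\K(-,S)$, naturally in the source. Retracts of representable presheaves on $\K$ are representable, so
\[
S=\bigoplus_{\lambda\in\sigma_g}S_\lambda,\qquad \Delta=\bigoplus_{\lambda\in\sigma_g}\Delta_\lambda,\qquad\Delta_\lambda=\id_{S_\lambda}.
\]
We label the summands of $S^\vee$ so that $S_\lambda^\vee$ is dual to $S_\lambda$.

A \emph{compression body along $c\subset S$} is $S\times I$ with a $2$-handle attached along $c$, with any $\theta$-structure, viewed as a cobordism from the compressed surface to $S$. If $c$ is nonseparating, the compressed surface is admissible of genus $g-1$.

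\begin{proposition}\label{prop:resolve}
Let $\lambda\in\sigma_g$.
\begin{enumerate}
\item If $\lambda$ is top, then $S_\lambda$ is invertible in $\K$.
\item Suppose $\lambda$ is not top. Let $c_1,\dots,c_{2g}$ be a chain of curves in $S$, so that consecutive curves meet once and other pairs are disjoint. Then $\Delta_\lambda$ lies in the thick subcategory of $\End_\K(S)$ generated by composites $S\to S'\to S$ of cobordisms, in which the second is a compression body along some $c_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The morphism $a=\coev_{S_\lambda}$ is a summand of a cylinder, so it is adjointable. Its unit $\C\to a^ra=I(S^1\times S)_\lambda$ is an equivalence by (G2). Its counit
\[
x:aa^r\longrightarrow\id_{S_\lambda\otimes S_\lambda^\vee}
\]
is nonzero by the triangle identity. The source and target of $x$ are each cut out of a union of two cylinders by the central idempotents $e_\lambda$. Both therefore have endomorphism algebra $\C$. By Lemma \ref{lem:basic}(2), $x$ has a left inverse, so it is an equivalence. Thus $a$ is an equivalence. (Compare \cite{SP}.)

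(2) Consider a triad that starts with surgery on $c_j\times\{1/2\}\subset S\times I$, with coefficient $-1$ relative to the surface framing. Its second term $D_j$ is the mapping cylinder of a Dehn twist, with some $\theta$-structure, and is an invertible morphism $S\to S$. Its third term $K_j$ is the $0$-surgery, which factors through a compression body along $c_j$. By Lemma \ref{lem:triangle}, the cone of $\nu_j:\Delta\to D_j$ lies in the thick subcategory generated by $K_j$.

The chain relation says that the $(4g+2)$-th power of the product of these twists is trivial. The corresponding composite of the $D_j$ is thus $S\times I$, with a bundle that differs from the product by a class in $H^1(S;\Z/2)$. Using the word twice removes this class. Compose the maps $\nu_j$ along this doubled word, always adding the new factor on the left. By Lemma \ref{lem:basic}(1), we obtain a homogeneous element $\nu\in H_*\End(\Delta)$. Its cone lies in the thick subcategory described in the statement.

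The component $\nu_\lambda$ is nilpotent or invertible, by (G2). If $\nu_\lambda^k=0$, then $\Delta_\lambda$ is a summand of the cone of $\nu_\lambda^k$, up to shift, and we are done.

Suppose instead that $\nu_\lambda$ is invertible. Then its first factor $\Delta_\lambda\to(D_1)_\lambda$ has a left inverse. Since $D_1$ is invertible, $(D_1)_\lambda$ has the same local endomorphism ring as $\Delta_\lambda$. So this factor is an equivalence. Apply $\Hom(\Delta,-)$ to the triad. The resulting exact sequence commutes with the $\mu$-operators, so $\lambda$ is not an eigenvalue on $H_*\Hom(\Delta,K_1)$.

On the other hand, this group is $I\bigl((S^1\times S')\#(S^1\times S^2)\bigr)$, where $S'$ is the compressed surface. The bundle is pulled back from $S'$ on the first summand. It is trivial on the second, because the sphere is homologous to the torus $S^1\times c_1$. A cancelling pair of a $1$-handle and a $2$-handle exhibits $I(S^1\times S')$ as a retract of this group, compatibly with the $\mu$-operators. Since $\lambda\in\sigma_{g-1}$, this contradicts (G2).
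\end{proof}

\section{Construction of the TQFT functor on surfaces}\label{sec:surfaces}

In this section, we construct $CI_2$ and find generators for its values.

\subsection{The K\"unneth formula}
Let $G$ be the group generated by $\Cl$ and the top summands $S_\lambda$ of all connected admissible surfaces. Each $L\in G$ is a direct summand of $R^\vee\otimes\Cl^\epsilon$, for some admissible closed surface $R$ and some $\epsilon\in\{0,1\}$. For every closed surface $X$, it follows that
\begin{equation}\label{eq:factor}
\Gamma(L\otimes X)\ \text{ is a direct factor of }\ \cC(R^\vee\sqcup X)\otimes\Cl^\epsilon.
\end{equation}
In particular, it is generated by adjointable morphisms, and the complexes of maps between them have finite-dimensional homology. So Lemma \ref{lem:picard} applies. Put $\K'=\Mod_\bA(\K)$, and define
\[
CI_2(X)=\Hom_{\K'}(\one,X)=\bigoplus_p\Gamma(L_p\otimes X).
\]
This is a lax symmetric monoidal functor $\BI_2\to\T_2$ that restricts to $CI$. Since $L_p\simeq\one$ in $\K'$, the description \eqref{eq:factor} has three consequences.
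\begin{itemize}
\item[(C1)] $CI_2(X)$ is generated by adjointable morphisms $\one\to X$ of $\K'$, and the complexes of maps between them have finite-dimensional homology.
\item[(C2)] $CI_2(X)$ is generated by the images of admissible cobordisms $N:R\to X$ with $R$ admissible.
\item[(C3)] For every allowed $N:X\to X'$, the functor $CI_2(N)$ preserves compact objects.
\end{itemize}
For (C3), note that gluing on $N$ sends generators of $\cC(R^\vee\sqcup X)$ to admissible manifolds.

Suppose $X$ is a connected boundary component of a $3$-manifold, and $R$ is a connected admissible surface in the interior of the same component. Join $X$ to $R$ by an arc whose interior misses $R$. A regular neighborhood of the union is a cobordism
\begin{equation}\label{eq:U}
U:(X\#R)\sqcup R^\vee\longrightarrow X.
\end{equation}
If $X$ is not admissible, then the source of $U$ is admissible.

\begin{theorem}\label{thm:surfaces}
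The functor $CI_2:\BI_2\to\T_2$ is symmetric monoidal.
\end{theorem}
\begin{proof}
By (C1) and Lemma \ref{lem:kunneth}(2), the structure maps are fully faithful. We must show that every object of $CI_2(X\sqcup X')$ is split.

We first prove, by induction on the genus, that a connected admissible surface $S$ lies in the image of $\T_2\to\K'$. In genus zero $S=0$. In general, it suffices by Lemma \ref{lem:kunneth}(3) to show that each $\Delta_\lambda$ is split. If $\lambda$ is top, then $S_\lambda$ is $\one$ or $\Cl$ in $\K'$. Otherwise, Proposition \ref{prop:resolve}(2) builds $\Delta_\lambda$ from morphisms that factor through surfaces of smaller genus. These are split by induction. Taking tensor products, we see that $\coev_S$ is split for every admissible $S$.

By induction on the number of components, it remains to treat a connected, non-admissible $X$ and an arbitrary $X'$. Take a generator $N\circ r$, with $N:R_0\to X\sqcup X'$ as in (C2) and $r\in CI_2(R_0)$. The component of $N$ containing $X$ is admissible, so it contains a neighborhood $U:S\to X$ as in \eqref{eq:U}, with $S$ admissible. The complement of $U$ is an allowed cobordism $N':S^\vee\sqcup R_0\to X'$. Then
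\[
N\circ r=\bigl(U\otimes(N'\circ(\id\otimes r))\bigr)\circ\coev_S .
\]
This object is split, by naturality of the structure maps.
\end{proof}

\subsection{Generators}
We say that a surface \emph{bounds} if it bounds a handlebody with $\theta$-structure. In the connected case this means that $w_2$ and the degree vanish. From now on, $T^3$ carries a nontrivial bundle.

\begin{lemma}\label{lem:match}
Let $X$ be a sphere or a torus that bounds. Then the cobordism $U$ of \eqref{eq:U} vanishes on $(X\#R)_\lambda\otimes R^\vee_{\lambda'}$ unless $\lambda=\lambda'$.
\end{lemma}
\begin{proof}
The endomorphism algebra of this summand of $U$ is a simultaneous generalized eigenspace in the Floer homology of the double of $U$. The double is connected, so the two eigenvalues of $\mu(\pt)$ agree on any nonzero eigenspace. The operator $\mu(X\#R)-\mu(R)=\mu(X)$ is nilpotent by Lemma \ref{lem:torus}.
\end{proof}

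We will also use the following observation. If $\lambda$ is top and $\varphi$ is any $\theta$-automorphism of $R$, then
\begin{equation}\label{eq:close}
CI_2(R_\lambda\otimes R_\lambda^\vee)\simeq\V\ \text{ is generated by a summand of }(\varphi\otimes\id)\circ\coev_R .
\end{equation}
Indeed, $R_\lambda$ is invertible and $\varphi$ restricts to an equivalence of $R_\lambda$. Thus a pair of top summands can be replaced by any gluing of the two boundary surfaces.

\begin{proposition}\label{prop:T3}
For every connected closed surface $X$, the image of $\Theta=(X\times I)\#T^3:X\to X$ generates $CI_2(X)$.
\end{proposition}
\begin{proof}
We first show that the punctured $T^3$ generates $CI_2(S^2)$, for the sphere that bounds. Let $\mathcal G_g$ be the subcategory generated by the images of the cobordisms $U:R\sqcup R^\vee\to S^2$, with $R$ of genus at most $g$. It contains the image of every allowed cobordism whose component at $S^2$ contains a connected admissible surface of genus at most $g$. By (C2), the $\mathcal G_g$ together generate $CI_2(S^2)$. Also $\mathcal G_0=0$.

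Let $R$ have genus $g\ge1$, and consider the image under $U$ of $R_\lambda\otimes R^\vee_{\lambda'}$. By Lemma \ref{lem:match}, we may assume $\lambda=\lambda'$. If $\lambda$ is not top, then $CI_2(R_\lambda)$ lies in the subcategory generated by the images of compression bodies, by Proposition \ref{prop:resolve}(2). So the image lies in $\mathcal G_{g-1}$. If $\lambda$ is top, use \eqref{eq:close} with a bundle automorphism $\varphi$ covering the identity. The image is then generated by a summand of the punctured $S^1\times R$. For $g\ge2$, choose $\varphi$ so that $w_2$ is nonzero on a torus $S^1\times a$. The image then lies in $\mathcal G_1$. For $g=1$, the manifold is a punctured $T^3$. All nontrivial bundles on $T^3$ are related by diffeomorphisms, so Lemma \ref{lem:basic}(1) completes this case.

For general $X$, let $h:X\sqcup S^2\to X$ be $X\times I$ with a ball removed. It is adjointable by (B1). The composite of $h^r$ with the ball $S^2\to\varnothing$ is a cylinder on $X$, which is invertible. Thus $CI_2(h^r)$ is conservative, and the image of $CI_2(h)$ generates. Now apply Theorem \ref{thm:surfaces} to $X\sqcup S^2$.
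\end{proof}

\begin{corollary}\label{cor:algebra}
For every closed surface $X$, the category $CI_2(X)$ is the derived category of a dg algebra with finite-dimensional homology. If $X$ is admissible, the algebra is homologically smooth.
\end{corollary}
\begin{proof}
By (C1), it suffices for the first claim to find one compact generator. If $X$ is admissible, then $CI_2(X)$ is dualizable, and its coevaluation is compact by (B1). This is smoothness. The coevaluation lies in the thick subcategory generated by finitely many objects $a_i\otimes a_i'$, and then $\bigoplus a_i$ is a compact generator.

If $X$ is connected and not admissible, then $\Theta$ factors through \eqref{eq:U} with $R$ a torus. By Proposition \ref{prop:T3} and (C3), $U$ sends a compact generator to a compact generator. Disconnected surfaces follow from Theorem \ref{thm:surfaces}.
\end{proof}

\section{Construction of the TQFT functor on circles}\label{sec:circles}

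In this section, we finish the proof of Theorem \ref{thm:main}. Fix a circle and a once-punctured torus $F$ with that boundary, both with $\theta$-structures. Relative to the boundary, there are two bundles on $F$, and we call the chosen one its \emph{parity}.

Let $T$ be a torus that bounds, and let $\alpha\subset T$ be an essential curve identified with $\partial F$. Attach $F\times I$ to $T\times I$ along a neighborhood of $\alpha$. This gives a cobordism
\[
\bar s:DF\longrightarrow T .
\]
It is the regular neighborhood of $T\cup F$ in any $3$-manifold with boundary $T$ in which $\alpha$ bounds $F$. We allow any $\theta$-structure on $\bar s$ that extends the given ones.

\begin{proposition}\label{prop:seifert}
The image of $CI_2(\bar s)$ generates $CI_2(T)$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:T3}, $CI_2(T)$ is generated by the image of $U:S\sqcup R^\vee\to T$, where $R$ is an admissible torus and $S=T\#R$ has genus two. The operator $\mu(S)$ has nonzero eigenvalue on the top summands of $S$, while $\mu(R)$ has only the eigenvalue zero. So $U$ vanishes on the top summands of $S$, by Lemma \ref{lem:match}.

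For the other summands we choose a particular chain. Let $\beta\subset T$ meet $\alpha$ once, and let $a,b\subset R$ meet once. On $S$, take
\[
c_1=\alpha,\qquad c_2=\beta\#b,\qquad c_3=a,\qquad c_4=b,
\]
where $c_2$ is the band sum, through the connected-sum tube, of $\beta$ and a parallel copy of $b$. By Proposition \ref{prop:resolve}(2), $CI_2(T)$ is generated by the images of cobordisms
\[
M_j=U\circ(Q_j\sqcup\id):S_j\sqcup R^\vee\longrightarrow T,
\]
where $Q_j$ is a compression body along $c_j$. We examine these in turn.

For $j=3,4$, the torus $R$ is compressible in $M_j$. So $M_j$ contains a sphere on which $w_2$ is nonzero. Its double has no flat connections, and hence $M_j=0$.

For $j=1$, the curve $\alpha$ bounds a disk in $M_1$.

For $j=2$, the manifold $M_2$ is the union of $T\times I$ and $R\times I$ along annular neighborhoods of $\beta$ and $b$. It contains a pair of pants with boundary $\alpha\subset T$, $a\subset R$ and a nonseparating curve $a'\subset S_2$. The torus $S_2$ is admissible and has the same degree as $R$. Therefore every orientation-preserving diffeomorphism $R\to S_2$ lifts to a $\theta$-isomorphism. Choose one that takes $a$ to $a'$, so that the pair of pants closes up to an orientable surface. Let $\widehat M_2:\varnothing\to T$ be the glued manifold.

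All summands of a torus are top, and $Q_2$ preserves the labels of summands. By Lemma \ref{lem:match} and \eqref{eq:close}, the image of $M_2$ lies in the subcategory generated by $\widehat M_2$. In $\widehat M_2$, the curve $\alpha$ bounds a punctured torus. Changing the gluing by a bundle automorphism that is nontrivial along $a$ changes the parity of this surface. So we may assume it has the parity of $F$.

Thus the images of the cobordisms of types $M_1$ and $\widehat M_2$ generate $CI_2(T)$. By Proposition \ref{prop:T3}, so do the images of $M_1\#T^3$ and $\widehat M_2\#T^3$. In $M_1\#T^3$, tube the disk either to a small torus or to an admissible torus in $T^3$, whichever gives the parity of $F$.

In both cases we now have a connected admissible cobordism $M$ to $T$ that contains $F$, with the correct bundle. The complement $M'$ of a neighborhood of $T\cup F$ is connected. It is admissible, since it contains $R$ in the first case and the summand $T^3$ in the second. Give the neighborhood the almost complex structure of $\bar s$. The total degree on $\partial M'$ is zero, so this structure extends over $M'$. By Lemma \ref{lem:basic}(1), $M\simeq\bar s\circ M'$ up to shift.
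\end{proof}

Now apply Lemma \ref{lem:base} to $\BI_3$ and $CI_2$. Let $\K_3$ be the resulting enlargement of $\T_3$, and put $CI_3(X)=\Gamma X$ for a closed $1$-manifold $X$.

\begin{lemma}\label{lem:ambi}
Every surface $E:\varnothing\to X$ without closed components is adjointable in $\K_3$, with right adjoint $E^l$.
\end{lemma}
\begin{proof}
By (B2), we have $E^l\dashv E$, with an adjointable unit $\eta$. The counit $\epsilon$ is the functor $CI_2(E^lE)\to\V$ induced by $E\times I$. It preserves compact objects by (C3), so it has a right adjoint in $\T_2$. Taking right adjoints in the triangle identities shows that $\epsilon^r$ and $\eta^r$ are the unit and counit of an adjunction $E\dashv E^l$; compare \cite[Remark 3.4.22]{Lurie}.
\end{proof}

\begin{theorem}\label{thm:circles}
The functor $CI_3:\BI_3\to\T_3$ is symmetric monoidal and restricts to $CI_2$. Moreover, $CI_3(S^1)$ is the category of right modules in $\T_2$ over $\cA=CI_2(F^lF)$.
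\end{theorem}
\begin{proof}
Closed components of a surface act by tensoring with objects of $\T_2$. So Lemma \ref{lem:ambi} shows that each $CI_3(X)$ is generated by adjointable morphisms, and Lemma \ref{lem:kunneth}(2) applies.

Let $X$ be a circle, and let $C=\coev_X$ be the annulus. Let $F^\vee:\varnothing\to X^\vee$ be the transpose of $F^l$. The manifold $F\times I$ gives a morphism
\[
s:F\otimes F^\vee\longrightarrow C\qquad\text{in }CI_3(X\sqcup X^\vee),
\]
which is adjointable by (B1). By Lemmas \ref{lem:ambi} and \ref{lem:kunneth}(1), we have $\Hom(C,C)=CI_2(T)$, where $T=C^lC$ is a torus that bounds. Likewise $\Hom(C,F\otimes F^\vee)=CI_2(DF)$, and composition with $s$ is $CI_2(\bar s)$.

Proposition \ref{prop:seifert} and Lemma \ref{lem:condense} show that $C$ lies in the submodule generated by $F\otimes F^\vee$. In particular $C$ is split, and by Lemma \ref{lem:kunneth}(3), $X$ lies in the image of $\T_3\to\K_3$. The same then holds for every closed $1$-manifold. Hence the symmetric monoidal functor $\BI_3\to\K_3$ factors through $\T_3$, and the factorization is $CI_3$.

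Every $b:\one\to X$ equals $(\id\otimes b^\vee)\circ C$, where $b^\vee:X^\vee\to\one$ is its transpose. The functor $(\id\otimes b^\vee)\circ-$ sends $F\otimes F^\vee$ to the tensor product of $F$ with an object of $\T_2$. So the atomic object $F$ generates $CI_3(X)$. Its endomorphism algebra is $CI_2(F^lF)$.
\end{proof}

Together with Corollary \ref{cor:algebra}, this proves Theorem \ref{thm:main}.

\section{Extension to points}\label{sec:points}

In this section, we prove Theorem \ref{thm:points}. One more application of Lemma \ref{lem:base} gives its first part.

\begin{corollary}\label{cor:point}
There are an enlargement $\K_4$ of $\T_4$ and a symmetric monoidal functor $CI_4:\BI_4\to\K_4$ with $\Omega CI_4=CI_3$.\qed
\end{corollary}

For the second part, let $\Alg_n(\V)$ be Haugseng's Morita category \cite{Haugseng}. We have $\Omega\Alg_n(\V)\simeq\Alg_{n-1}(\V)$. We view algebras and bimodules in $\Alg_1(\V)$ as module categories and functors. A symmetric monoidal functor $\BI_1\to\V$ \emph{induces instanton homology} if its homology is monoidally identified with $I$ on objects, and each of its cobordism maps is a nonzero multiple of the map for $I$. This condition does not depend on the normalization in Proposition \ref{prop:CI}.

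\begin{lemma}\label{lem:proper}
Let $Z:\BI_2\to\Alg_1(\V)$ be a symmetric monoidal functor that induces instanton homology. For every admissible closed surface $X$, the algebra $B=Z(X)$ has finite-dimensional homology.
\end{lemma}
\begin{proof}
In $\mathrm{Bord}_4^\theta$, the cylinder $\ev:X^\vee\sqcup X\to\varnothing$ has a right adjoint. Put $Y=\ev\circ\ev^r$. The unit $\eta:\id\to\ev^r\ev$ is allowed. The counit $t:Y\to\varnothing$ is $D^2\times X$, which is not allowed, but by (G1) it defines a map $I(t):Z(Y)\to\C$ up to homotopy. Consider
\[
\rho:Z(\ev)\xrightarrow{\ Z(\ev\cdot\eta)\ }Z(Y)\otimes Z(\ev)\xrightarrow{\ I(t)\otimes\id\ }Z(\ev).
\]

We claim that $\rho$ is a nonzero multiple of the identity. Let $e:\varnothing\to X\sqcup X^\vee$ be the transpose of $\ev$. It is adjointable by (B1), so maps $Z(e)\to H\otimes Z(e)$ correspond, naturally in $H\in\V$, to classes in $H\otimes Z(e^re)$. The first arrow of $\rho$ corresponds to the class of an allowed cobordism $\varnothing\to Y\sqcup e^re$. By the triangle identity, capping this cobordism with $t$ gives the unit of $e\dashv e^r$, which corresponds to the identity. The composition law for $I$ proves the claim.

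Identify $Z(X^\vee\sqcup X)$ with the category of $B$-bimodules, and let $P$ be the free bimodule of rank one. Then $Z(\ev)(P)\simeq B$. Since $P$ is compact, the map
\[
Z(\eta)_P:P\longrightarrow Z(\ev^r)(\C)\otimes B
\]
factors through $Z(\ev^r)(\C)\otimes B_0$ for a finite-dimensional complex $B_0$. Hence the equivalence $\rho_P:B\to B$ factors through $B_0$.
\end{proof}

\begin{theorem}\label{thm:nogo}
No symmetric monoidal functor $Z:\BI_4\to\Alg_3(\V)$ induces instanton homology.
\end{theorem}
\begin{proof}
Suppose $Z$ exists. Let $S$ be an admissible surface of genus two and $c\subset S$ a nonseparating curve. We may assume that the $\theta$-structure near $c$ is induced by the tangent framing of $c$. The rotation action on $c$ then defines a Dehn twist $\tau:S\to S$ in $\BI_2$.

We first show that $Z(\tau)$ is induced by an algebra automorphism. Let $\mathcal M$ be the Morita $(\infty,1)$-category of algebras and bimodules in the category of $E_2$-algebras. By the construction of $\Alg_3(\V)$, there is an essentially surjective symmetric monoidal functor $\mathcal M\to\Alg_3(\V)$. Every object of $\mathcal M$ is dualizable, and $\Omega\mathcal M$ is the space of $E_2$-algebras and their isomorphisms. By the cobordism hypothesis in dimension one \cite{Lurie,Harpaz}, the restriction of $Z$ to framed $1$-manifolds lifts to $\mathcal M$. So $Z(c)$ is an $E_2$-algebra $A$, on which rotations act by algebra automorphisms.

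Cut $S$ along $c$ and a parallel curve $c'$. This presents $Z(S)$ as $B=B_2\otimes_{A\otimes A'}B_1$, where $A'=Z(c')$ and the $B_i$ are algebras over $A\otimes A'$. Restriction along the loop of automorphisms of $A$ gives an automorphism of $B_1$ as an algebra over $A\otimes A'$. It induces an algebra automorphism $\vartheta$ of $B$. By functoriality, $Z(\tau)$ is restriction of scalars along $\vartheta^{\pm1}$. In particular, it does not change the underlying complex of a module.

Choose a curve $d$ that meets $c$ once. View a compression body along $d$ as a cobordism $N:\varnothing\to S\sqcup R^\vee$, where $R$ is an admissible torus. Since $N$ is adjointable, $M=Z(N)$ is a perfect module over $B'=B\otimes Z(R^\vee)$. So $M$ is a retract of a module with finitely many cells, say $k$. By Lemma \ref{lem:proper}, $H_*M$ is finite-dimensional. For $Y_n=N^r\circ(\tau^n\sqcup\id)\circ N$, we obtain
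\[
\dim I(Y_n)=\dim H_*\Hom_{B'}\bigl(M,Z(\tau^n\sqcup\id)M\bigr)\le k\dim H_*M ,
\]
a bound independent of $n$.

But $Y_n$ is $T^3\#L(n,\pm1)$, with a nontrivial bundle on $T^3$. For odd $n$ the bundle is trivial on the lens space, so $I(Y_n)$ consists of two copies of its framed instanton homology. The latter has Euler characteristic $n$ \cite{Scaduto}. This is a contradiction.
\end{proof}

\begin{remark}
By extension of scalars, Theorem \ref{thm:nogo} also excludes $E_3$-algebras in $2$-periodic complexes over $\Z$. Apart from cobordisms of dimension at most two, the proof uses only cylinders and compression bodies between admissible surfaces, and their products with an interval. It therefore does not depend on our conventions for non-admissible $3$-manifolds.
\end{remark}

\end{document}
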